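\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Fol}{\operatorname{Fol}}

\begin{document}

\title[Sharp uniform non--amenability]{Asymptotically sharp uniform
non--amenability of free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the uniform Kazhdan constant of the regular
representation of the free Burnside group $B(m,n)$ tends to that of
the free group $F_m$ as $n$ tends to infinity through all integers,
odd or even. The reason is that every generating set of $B(m,n)$
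contains $m$ elements whose Cayley graph is almost a forest. It also
follows that the minimal exponential growth rate of $B(m,n)$ tends to
$2m-1$, and that the regular representations of these groups converge
strongly to that of $F_m$, uniformly over generating $m$--tuples.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $X$, acting on
$L^2(G)$ by left translations. Put
$$
\alpha(G,X)=\inf_{\|v\|=1}\ \max_{x\in X}\|xv-v\|,
\qquad \alpha(G)=\inf_X\alpha(G,X).
$$
The first number is positive exactly when $G$ is non--amenable. If the
second is positive, $G$ is called {\it uniformly non--amenable}. For
the free group of rank $m\ge 2$, Kesten's computation \cite{K} gives
$$
\alpha(F_m)=\sqrt{2-\frac{2\sqrt{2m-1}}{m}},
$$
since every generating set of $F_m$ contains a basis of a free
subgroup of rank $m$. No $m$--generated group has a larger constant,
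because $\alpha$ does not increase in quotients.

We are concerned with the free Burnside group $B(m,n)$ of rank
$m\ge2$ and exponent $n$. Adian \cite{A} proved that it is
non--amenable for odd $n\ge665$, and Cascioli, Shepherd and Tent
\cite{CST} lowered this bound to $557$. Osin \cite{Os} showed that
$\alpha(B(m,n))>0$ for large odd $n$. Atabekyan \cite{At} extended
this to all non--cyclic finitely generated subgroups and all odd
$n\ge1003$. Both authors find a basis of a copy of $B(2,n)$ in a ball
whose radius is polynomial in $n$, so their lower bounds tend to zero
as $n$ grows. On the other hand, with respect to the standard basis,
the cogrowth and the growth rate of $B(m,n)$ approach those of $F_m$
for large odd $n$ (see \cite{A}, \cite{C13}). This suggests the
following.

\medskip
{\bf Question.} {\it Is $B(m,n)$ almost as non--amenable as $F_m$ with
respect to every generating set?}
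\medskip

Our main result gives a positive answer, with no arithmetic
restriction on the exponent.

\begin{thm}\label{main}
For every $\e>0$ there exists $N$ such that
$$
\alpha(F_m)-\e<\alpha(B(m,n))<\alpha(F_m)
$$
for all $m\ge2$ and all integers $n\ge N$.
\end{thm}

We derive it from a combinatorial statement. Let $Y=(y_1,\ldots,y_k)$
be a tuple of elements of a group $G$. Its {\it girth} is the least
length of a non--empty reduced word $w$ with $w(Y)=1$. For a finite
set $A\subseteq G$ let $e_Y(A)=\sum_i|A\cap Ay_i|$. This is the number
of edges spanned by $A$ in the Cayley graph of $G$ with respect to
$Y$.

\begin{defn}
The tuple $Y$ is {\it $\e$--free} if its girth is at least $1/\e$ and
$e_Y(A)\le(1+\e)|A|$ for every finite $A\subseteq G$.
\end{defn}

\begin{thm}\label{forest}
For every $m\ge2$ and $\e>0$ there exists $N$ such that, for all
$n\ge N$, every generating set of $B(m,n)$ contains an $\e$--free
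$m$--tuple.
\end{thm}

This controls the norm of every element of the group algebra. Below,
all operator norms are taken in regular representations.

\begin{cor}\label{strong}
For every $z\in\mathbb C[F_m]$ we have
$$
\lim_{n\to\infty}\ \sup_Y\ \bigl|\,\|z(Y)\|-\|z\|\,\bigr|=0,
$$
where $Y$ runs over the generating $m$--tuples of $B(m,n)$.
\end{cor}

Two other uniform invariants can be treated in the same way. The
{\it minimal exponential growth rate} and the {\it F\o lner constant}
\cite{ABL} of $G$ are
$$
\omega(G)=\inf_X\lim_{s\to\infty}|\{g:|g|_X\le s\}|^{1/s},
\qquad
\Fol(G)=\inf_X\inf_A\frac{|\partial_XA|}{|A|}.
$$
Here $A$ is finite and non--empty, and $\partial_XA$ consists of those
$a\in A$ for which $aX^{\pm1}\not\subseteq A$. For large odd $n$,
Coulon and Steenbock \cite{CS} proved that $\omega(B(m,n))$ is bounded
away from $1$ independently of $n$. We determine the limit.

\begin{cor}\label{growth}
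For every $m\ge2$,
$$
\lim_{n\to\infty}\omega(B(m,n))=2m-1,\qquad
\lim_{n\to\infty}\Fol(B(m,n))=\frac{2m-2}{2m-1}.
$$
\end{cor}

Call $n$ {\it admissible} if it is odd or divisible by $128$. Most of
the paper is devoted to the following local--to--global principle, in
which the tuple need not generate the group.

\begin{thm}\label{girth}
For every $k\ge2$ and $\e>0$ there exists $N$ such that, for all
$m\ge 2$ and all admissible $n\ge N$, every $k$--tuple in $B(m,n)$ of
girth at least $N$ is $\e$--free.
\end{thm}

It also yields a bound for subgroups which does not depend on the
exponent.

\begin{cor}\label{sub}
There exist $c>0$ and $N$ such that $\alpha(H)\ge c$ for every
infinite finitely generated subgroup $H$ of $B(m,n)$, whenever
$m\ge2$ and $n\ge N$ is admissible.
\end{cor}

Our proof uses compactness and gives no estimate for $N$. Nor does it
decide whether, for a fixed exponent, the above infima are attained on
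the standard basis.

To prove Theorem \ref{girth}, we show that a finite graph with too
many edges must contain paths going to infinity, which is absurd. For
the standard basis, an argument of this kind, based on power--free
words, appears in \cite{CST}. For arbitrary tuples we use the
hyperbolic approximations of Delzant--Gromov \cite{DG} and Coulon
\cite{C14}, \cite{C18}. We select an approximation by the method of
\cite{CS}, and pass to an action on an $\mathbb R$--tree as in
\cite{CSe} and \cite{FS}. At the same time the finite graphs converge
to a unimodular random tree in the sense of \cite{AL}. Our treatment
of this tree is inspired by the work of Adams \cite{Ad} on treed
equivalence relations.

\section{Approximating free Burnside groups}

In this section we quote the facts about Burnside groups that we need
and deduce Theorem \ref{scale} from them. We write $|x-y|$ for the
distance in a metric space and
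$(x,y)_z=\frac12(|x-z|+|y-z|-|x-y|)$ for the Gromov product. A space
is $\delta$--hyperbolic if
$(x,z)_w\ge\min\{(x,y)_w,(y,z)_w\}-\delta$ for all $x,y,z,w$.

Let $\X$ be a length space, $\LL$ a family of rectifiably connected
subsets, and $\lambda,\rho>0$. Multiply the metric of $\X$ by
$\lambda$ and attach a hyperbolic cone of radius $\rho$ along each
member of $\LL$. The result is the {\it cone--off} $\dot\X$, whose
metric we denote by $\dot d$. We use the following features of this
construction \cite[Sections 4, 5]{C14}. Distinct apices are at
distance at least $2\rho$. A point of a cone at distance $\rho-t$ from
the apex is at distance $t$ from $\X$. For $x,x'\in\X$, the number
$\dot d(x,x')$ is the infimum of the costs of finite sequences in $\X$
leading from $x$ to $x'$. A step from $y$ to $y'$ costs
$\lambda|y-y'|$. If both points lie in one member of $\LL$, the step
may instead be made through the cone, at a cost of at least
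$\mu(\lambda|y-y'|)$, where
$$
\mu(t)=\min\{2\operatorname{arsinh}(t/\pi),\,2\rho\}.
$$
The function $\mu$ is non--decreasing and subadditive, and
$\frac12\min\{t,1\}\le\mu(t)\le t$ when $\rho\ge1$. In particular,
\begin{equation}\label{mu}
\mu(\lambda|x-x'|)\le\dot d(x,x')\le\lambda|x-x'|.
\end{equation}

\begin{thm}[Delzant--Gromov, Coulon]\label{approx}
There are constants $\delta,\kappa,\rho_0\ge1$ such that for each
$\rho\ge\rho_0$ there is $N$ with the following property. Let $m\ge2$
and let $n\ge N$ be admissible. Then there exist
$\lambda\in(0,1/\rho]$ and groups $G_0=F_m$, $G_{j+1}=G_j/K_j$ with
direct limit $B(m,n)$ such that the following hold.
\begin{enumerate}
\item[(a)] $G_j$ acts properly and cocompactly on a
$\delta$--hyperbolic length space $\X_j$. The space $\X_0$ is the
Cayley tree with edges of length $\rho$.
\item[(b)] If $U\subseteq G_j$ generates a subgroup which is not
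virtually cyclic, then the set of points moved by at most $t$ by all
elements of $U$ has diameter at most $\kappa(t+1)$.
\item[(c)] $\X_j$ carries a $G_j$--invariant, possibly empty, family
of subsets $\LL_j$. If $\Lambda\in\LL_j$ and $y,y'\in\Lambda$, then
$\operatorname{dist}(x,\Lambda)\le(y,y')_x+\kappa$ for all $x$. Any
three points of $\Lambda$ can be named $y,y',y''$ so that
$(y',y'')_y\le\kappa$. The $t$--neighborhoods of two distinct members
of $\LL_j$ meet in a set of diameter at most $2t+\kappa$.
\item[(d)] The cone--off $\dot\X_j$ defined by $\LL_j,\lambda,\rho$ is
$\delta$--hyperbolic, and $\X_{j+1}=\dot\X_j/K_j$. The group $K_j$
acts freely on $\X_j$. The projection $\dot\X_j\to\X_{j+1}$ preserves
distances on each ball of radius $\rho/20$ centered in $\X_j$.
\end{enumerate}
\end{thm}

{\it On the proof.} This is the sequence obtained by iterating the
induction step of \cite{C14}, \cite[Proposition 6.1]{C16} for odd $n$,
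and that of \cite[Section 5]{C18} for $n$ divisible by $128$. A free
action on a tree with long edges satisfies the induction hypotheses,
whatever the rank. Item (d) is the small cancellation theorem used in
each step. Item (b) is the Margulis lemma
\cite[Proposition 3.5]{C18}, combined with the bounds on the
invariants $A$ and $\nu$ maintained by the induction. The members of
$\LL_j$ are the cylinders of the short loxodromic elements. They are
uniformly quasi--convex quasi--lines, and their overlaps are bounded
by (b); this gives (c), see \cite[Section 2]{C14}.

The order of the constants matters to us. The small cancellation
theorem holds for every $\rho\ge\rho_0$ with the same hyperbolicity
constant \cite[Section 5.1]{C16}, \cite[Section 4]{C18}. The bound on
$\nu$ is absolute, and the bound on $A$ depends only on $\nu$ and
$\delta$. So the choice of $\rho$ affects only $N$ and the rescaling
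factor $\lambda$, and the latter can be made as small as we wish by
increasing $N$. For odd exponents, the construction with radius
tending to infinity is also written out in \cite{CSe}.

\begin{lem}[\cite{Ol}; {\cite[Theorem 5.5]{C18}}, see also
\cite{Iv}]\label{finite}
If $n$ is admissible and large enough, every finite subgroup of
$B(m,n)$ is cyclic or embeds in a direct product of dihedral groups.
In particular, it is metabelian.
\end{lem}

We now describe a property of subsets which passes from $\X_j$ to
$\X_{j+1}$.

\begin{defn}
Let $b\ge10(\delta+\kappa)$. A non--empty subset $Z$ of a
$\delta$--hyperbolic space is {\it $(b,L)$--branching} if for every
$z\in Z$ there are $w_1,w_2,w_3\in Z$ such that
$$
100b\le|z-w_s|\le L,\qquad (w_s,w_t)_z\le b\quad(s\ne t).
$$
\end{defn}

A sequence $(z_i)$ will be called a {\it chain} if
$100b\le|z_i-z_{i+1}|\le L$ and $(z_{i-1},z_{i+1})_{z_i}\le b+\delta$
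for all $i$. By the usual lemma on broken geodesics
\cite[Lemma 1]{ArL}, a chain satisfies
\begin{equation}\label{chain}
(z_p,z_q)_{z_i}\le2b,\qquad
|z_p-z_{i+1}|\ge|z_p-z_i|+|z_i-z_{i+1}|-4b
\end{equation}
for $p\le i\le q$. Suppose that a chain in a branching set ends with
$z_{i-1},z_i$. At most one of the three points $w_s$ attached to $z_i$
has $(z_{i-1},w_s)_{z_i}>b+\delta$, so at least two of them continue
the chain. In particular, branching sets are unbounded.

\begin{lem}\label{persist}
For every $\ell\ge1$ there are $b',L'$, depending only on $\ell$, with
the following property. If $\rho>20L'$ and $Z\subseteq\X_j$ is
$(b,L)$--branching with $\lambda L\le\ell$, then the image of $Z$ in
$\X_{j+1}$ is $(b',L')$--branching.
\end{lem}

\begin{proof}
Say that $\Lambda\in\LL_j$ is {\it close} to $z$ if
$\operatorname{dist}(z,\Lambda)\le4b$. Consider a chain in $Z$ ending
with $z_{i-1},z_i$, and two continuations $w,w'$ as above. Since
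$8b+\kappa<100b$, at most one $\Lambda$ is close to both $z_{i-1}$ and
$z_i$. The Gromov product of any two of the points $z_{i-1},w,w'$ at
the third is at least $96b$. By (c), $\Lambda$ cannot be close to all
three. So we can choose $z_{i+1}$ in such a way that no member of
$\LL_j$ is close to all of $z_{i-1},z_i,z_{i+1}$.

Fix $z_0\in Z$. Starting with the three points attached to $z_0$ and
following this rule, we obtain three infinite chains issuing from
$z_0$. Any two of them form a chain $(z_i)_{i\in\mathbb Z}$, and no
member of $\LL_j$ is close to four consecutive points of it.

Fix $p<q$ and consider the $1$--Lipschitz function
$\varphi(x)=(x,z_q)_{z_p}$ on $\X_j$. It takes values in
$[0,|z_p-z_q|]$. By (\ref{chain}), the numbers
$\varphi(z_p),\ldots,\varphi(z_q)$ increase from one end of this
interval to the other, in steps of size at most $L$. We claim that
$\varphi$ varies by at most $5L$ on each $\Lambda\in\LL_j$. Otherwise
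there are $y,y'\in\Lambda$ and four consecutive points $z=z_i$ with
$\varphi(y)+3b<\varphi(z)<\varphi(y')-3b$. The identity
$$
(x,z_p)_z-(x,z_q)_z=\varphi(z)-\varphi(x)
$$
shows that $(y,z_p)_z>3b$ and $(y',z_q)_z>3b$. As
$$
2b\ge(z_p,z_q)_z\ge\min\{(z_p,y)_z,(y,y')_z,(y',z_q)_z\}-2\delta,
$$
we get $(y,y')_z\le3b$. Hence $\Lambda$ is close to all four points,
a contradiction.

Thus along any step, whether or not it goes through a cone,
$\lambda\varphi$ changes by at most $10\ell$ times the cost of the
step. It follows that $\lambda|z_p-z_q|\le10\ell\,\dot d(z_p,z_q)$.
Choose real numbers $s_i$ with
$s_{i+1}-s_i=\lambda|z_i-z_{i+1}|\le\ell$. By (\ref{mu}) and
(\ref{chain}),
$$
\frac{s_q-s_p}{20\ell}\le\dot d(z_p,z_q)\le s_q-s_p
\qquad\text{for all }p<q.
$$
So our chain is a quasi--geodesic of $\dot\X_j$ with constants
depending only on $\ell$. By stability of quasi--geodesics, there is
$b'=b'(\ell)\ge10(\delta+\kappa)$ such that $(z_p,z_q)_{z_0}\le b'$ in
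$\dot\X_j$ whenever $p<0<q$. On each of the three chains take the
first point whose $\dot d$--distance from $z_0$ is at least $100b'$.
That distance is at most $L'=100b'+\ell$. By (d), the projection to
$\X_{j+1}$ preserves all distances between $z_0$ and these three
points.
\end{proof}

The {\it energy} of a finite tuple $S$ in $G_j$ is
$E(S)=\inf_{x\in\X_j}\max_{s\in S}|sx-x|$.

\begin{thm}\label{scale}
For every $C\ge1$ one can choose $\rho$, and hence $N$, in Theorem
\ref{approx} so that the following holds. Every finite tuple in
$B(m,n)$ generating an infinite subgroup has a lift $S$ to some $G_j$
such that $E(S)>C$ and
\begin{enumerate}
\item[1)] for any $b$, every $(b,CE(S))$--branching subset of $\X_j$
has infinite image in $\X_l$ for all $l\ge j$;
\item[2)] non--trivial elements of $G_j$ of length at most $C$ with
respect to $S$ have non--trivial images in $B(m,n)$.
\end{enumerate}
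\end{thm}

\begin{proof}
Put $\ell=C\pi\sinh(C+1)$, take $L'$ from Lemma \ref{persist}, and let
$\rho>\max\{\rho_0,100\ell,20L'\}$. Every lift of the tuple to $G_0$
has energy at least $\rho>C$, and the maps $\X_j\to\X_{j+1}$ are
$\lambda$--Lipschitz. So there is a least $j\ge0$ such that some lift
$S'$ to $G_{j+1}$ has energy at most $C$. Take a point $x$ moved by
less than $C'=C+\frac12$ by all elements of $S'$.

If $x$ were within $\rho-C'/2$ of the image of an apex, then $S'$
would move this image by less than $2\rho$ and so would fix it. This
is impossible, since the action is proper and $\langle S'\rangle$ is
infinite. Hence $x$ is within $C'/2$ of the image of some $y\in\X_j$.
We can therefore lift $S'$ to a tuple $S$ in $G_j$ such that
$\dot d(y,sy)<2C'$ for $s\in S$. By (\ref{mu}),
$\lambda|sy-y|\le\pi\sinh(C+1)$, and thus $\lambda CE(S)\le\ell$. The
minimality of $j$ gives $E(S)>C$.

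Since $\lambda L'\le1\le\ell$, Lemma \ref{persist} can be applied at
the levels $j,j+1,\ldots$ in turn. This proves 1). An element of
length at most $C$ moves the image of $y$ in $\dot\X_l$ by at most
$\ell<\rho/20$, for each $l\ge j$. By (d), no non--trivial element of
$K_l$ does so. This proves 2).
\end{proof}

\section{Sufficient conditions for branching}

This section makes no use of Burnside groups. Its goal is Theorem
\ref{tripods}, which will supply the branching sets.

\begin{defn}
A non--empty graph is {\it $D$--thick} if all its vertices have degree
at least $2$ and every reduced path of length $D$ contains a vertex of
degree at least $3$. It is {\it thick} if it is $D$--thick for some
$D$.
\end{defn}

Note that balls in a thick tree grow exponentially. By a {\it core
graph} we mean a finite connected graph all of whose vertices have
degree at least $2$. Fix a core graph $\Gamma$ with universal cover
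$\tG$ and deck group $H$, a free group of rank $r\ge2$.

Consider the compact space of pairs $(\tau,u)$ modulo $H$, where
$\tau$ is a subtree of $\tG$ and $u$ is a vertex of $\tau$, called the
root. Each oriented edge of $\Gamma$ defines a homeomorphism between
two clopen subsets of this space: move the root along the lift of the
edge, if that lift lies in $\tau$. A probability measure $\nu$ is
{\it invariant} if these maps preserve it. Such a measure satisfies
the {\it mass transport principle}
$$
\EE\sum_{v\in\tau}F(\tau,u,v)=\EE\sum_{v\in\tau}F(\tau,v,u)
$$
for all $H$--invariant Borel functions $F\ge0$. In particular, a
property which holds almost surely at the root holds almost surely at
all vertices. An object attached to $\tau$, possibly by using
additional randomness, is {\it equivariant} if its law depends on
$\tau$ in a Borel and $H$--equivariant way and does not depend on the
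root. The principle remains valid when $F$ depends on such objects.

A non--empty finite graph $\Omega$ immersed in $\Gamma$ defines an
invariant measure $\nu_\Omega$: choose a vertex of $\Omega$ uniformly,
and embed the universal cover of its component in $\tG$. Weak limits
of invariant measures are invariant.

\begin{lem}\label{prune}
{\rm (a)} A finite graph with $a$ vertices and more than $(1+1/D)a$
edges has a $D$--thick subgraph.

{\rm (b)} Let $\nu$ be invariant and let $\sigma$ be an equivariant
spanning subgraph of $\tau$ with $\EE\deg_\sigma(u)>2$. Then $\sigma$
contains a thick tree with positive probability.
\end{lem}

\begin{proof}
Let $U$ consist of the vertices of degree at most $1$ and of the
vertices of those reduced paths of length $D$ along which all degrees
are at most $2$. A component of the subgraph spanned by $U$ having
$s<\infty$ vertices meets at most $s+1$ edges. Equality forces it to
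be a segment of vertices of degree $2$, and then $s>D$. So deleting
$U$ removes at most $1+1/D$ edges per vertex. Repeating the deletion
until $U$ is empty proves (a).

In (b), choose $D$ so that
$\frac12\EE\deg_\sigma(u)-(1+1/D)\PP(u\in\sigma)>0$. An infinite
component of $U$ is a ray or a line, and the edges meeting it can be
distributed equivariantly among its vertices with mass at most $1$ per
vertex. By mass transport, deleting $U$ does not decrease the above
quantity. Hence the intersection of the successive subgraphs is
non--empty with positive probability. It is then $D$--thick, since the
degree of each vertex eventually stabilizes.
\end{proof}

For the rest of the section, $H$ acts on an $\mathbb R$--tree $T$
minimally, without a global fixed point, and with cyclic (possibly
trivial) arc stabilizers. We fix an equivariant map $f:\tG\to T$ which
is linear on edges. We need one result about such actions.

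\begin{lem}[Gaboriau--Levitt, {\cite[Section III]{GL}}]\label{GL}
The stabilizer of each point of $T$ has rank at most $r$.
\end{lem}

Note also that only countably many points of $T$ have non--cyclic
stabilizers, because two non--commuting elements have at most one
common fixed point. Let $N_R(v)$ denote the ball of radius $R$ about
$v$ in $\tG$. The next lemma rests on the well--known polynomial
growth of orbits of finite systems of partial isometries.

\begin{lem}\label{poly}
Let $p\in T$ have cyclic stabilizer and let $R\in\mathbb N$. There is
no thick subtree $\sigma\subseteq\tG$ such that $p\in f(N_R(v))$ for
all vertices $v$ of $\sigma$.
\end{lem}

\begin{proof}
Suppose that $\sigma$ exists. Write each vertex as $v=g_v\bar v$,
where $g_v\in H$ and $\bar v$ belongs to a fixed finite set of
representatives. The points $p_v=g_v^{-1}p$, $v\in\sigma$, lie in a
finite union of segments, which we parametrize by arc length. For
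adjacent $v,v'$, the point $p_{v'}$ is the image of $p_v$ under one of
finitely many elements of $H$. In coordinates, these elements act by
maps $t\mapsto\pm t+c$, with $c$ in a finite set. So, as $v$ runs over
a ball of radius $s$ in $\sigma$, the number of points $p_v$ is
bounded by a polynomial in $s$.

Vertices with the same pair $(p_v,\bar v)$ lie in one orbit of the
stabilizer of $p$. This is a cyclic group acting freely on $\tG$, so
an orbit has at most $2s+1$ points in the ball. Thus $\sigma$ has
polynomial growth and cannot be thick.
\end{proof}

From now on we assume that the invariant measure $\nu$ satisfies the
following condition.

\medskip
$(*)$ {\it Almost surely, $\tau$ is thick and is not contained in the
minimal invariant subtree of any non--trivial proper subgroup of $H$
of rank at most $r$.}

\begin{lem}\label{nocenter}
On no root--independent set of positive measure can one assign to
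$\tau$, equivariantly, a point of the completion of $T$ or a
non--empty finite set of ends of the tree $f(\tau)$.
\end{lem}

\begin{proof}
Suppose that this is possible, and condition on the set in question.
We project the point to the closure of $f(\tau)$, or choose one of the
ends uniformly at random. Denote the result by $c$. After conditioning
again, one of four cases holds almost surely.

{\it Case 1: $c\in f(\tau)$ has a non--cyclic stabilizer $V$.} Let
$\tau_V\subseteq\tG$ be the minimal $V$--invariant subtree. Let each
vertex of $\tau\setminus\tau_V$ send unit mass to its neighbor in the
direction of $\tau_V$, provided that neighbor is in
$\tau\setminus\tau_V$. Each vertex $v$ of $\tau\setminus\tau_V$ sends
at most $1$ and receives at least $\deg_\tau(v)-1\ge1$. By mass
transport all these vertices have degree $2$. If there were any, then
moving away from $\tau_V$ we would contradict thickness. So
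$\tau\subseteq\tau_V$. In view of Lemma \ref{GL}, this contradicts
$(*)$.

In the other cases we define equivariant points $p(v)\in f(\tau)$ for
vertices $v\in\tau$. Almost surely they have cyclic stabilizers. With
probability as close to $1$ as we wish, $p$ is defined and takes the
same value at the root and at all its neighbors.

{\it Case 2: $c\in f(\tau)$ has a cyclic stabilizer.} Put $p(v)=c$.

{\it Case 3: $c$ lies in the closure of $f(\tau)$, but not in
$f(\tau)$.} The segments $[f(v),c)$ lie in $f(\tau)$, and any two of
them coincide near $c$. Choose $t\in(0,t_0)$ uniformly. Let $p(v)$ be
the point of $[f(v),c)$ at distance $t$ from $c$, if there is one, and
take $t_0$ small.

{\it Case 4: $c$ is an end.} Choose a family of horospheres about $c$,
spaced $t_0$ apart, with uniformly distributed offset. Let $p(v)$ be
the first point of the ray $[f(v),c)$ on one of them. The rays of
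adjacent vertices merge within a bounded distance, so it suffices to
take $t_0$ large.

In Cases 3 and 4 the law of $p(v)$ given $\tau$ has no atoms, so its
stabilizer is indeed almost surely cyclic.

Let $\sigma$ consist of those edges of $\tau$ at whose endpoints
$v,v'$ the function $p$ is defined and has a common value lying in
$f(N_R(v))\cap f(N_R(v'))$. Thickness gives $\EE\deg_\tau(u)>2$.
Choosing first $t_0$ and then a large $R$, we obtain
$\EE\deg_\sigma(u)>2$. By Lemma \ref{prune}, $\sigma$ contains a thick
tree with positive probability. The function $p$ is constant on this
tree, contrary to Lemma \ref{poly}.
\end{proof}

Let $\Delta$ be the maximal degree in $\Gamma$. Denote by $P$ the
symmetric Markov kernel on $\tau$ which moves to each neighbor with
probability $1/(2\Delta)$ and otherwise stays put. We will use the
following {\it maximum principle}: a bounded equivariant function $g$
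on the vertices of $\tau$ with $g\le Pg$ is almost surely constant on
$\tau$. Indeed, mass transport gives $\EE g=\EE Pg$. Hence $g=Pg$, and
then
$$
\EE\sum_vP(u,v)(g(u)-g(v))^2=2\EE\bigl(g\cdot(g-Pg)\bigr)=0.
$$
For a vertex $w$ of $\tG$, an integer $M$, and a point $y\in T$ at
positive integer distance from $f(w)$, define the sets of vertices
$$
\beta(w,M)=\{v:|f(v)-f(w)|\le M\},\qquad
\Sh(w,y)=\{v:y\in[f(w),f(v)]\}.
$$
We call $\Sh(w,y)$ a {\it shadow of depth} $|f(w)-y|$. For a fixed
$w$, shadows of the same depth are disjoint.

\begin{lem}\label{spread}
For every $\eta>0$ there are an integer $d\ge1$ and a finite convex
combination $Q$ of powers of $P$ such that
\begin{equation}\label{Q}
\EE\,Q\bigl(u,\beta(u,300d)\bigr)<\eta,\qquad
\EE\sum_{y:\,|y-f(u)|=d}Q\bigl(u,\Sh(u,y)\bigr)^2<\eta.
\end{equation}
\end{lem}

\begin{proof}
The sets $\beta(w,M)$ and the shadows generate a countable
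$H$--invariant algebra $\mathcal A$. Put
$Q_t=\frac1t(P+\cdots+P^t)$. Represent each pair $(\tau,u)$ with its
root in a fixed set of representatives of the vertices modulo $H$.
Along a subsequence, $Q_t(u,A)$ converges weakly in $L^2(\nu)$, for
every $A\in\mathcal A$, to a function $\theta_u(A)$. We extend
$\theta$ to all vertices of $\tau$ by equivariance. Almost surely each
$\theta_u$ is a finitely additive probability measure on $\mathcal A$
which vanishes on sets disjoint from $\tau$. Since $PQ_t-Q_t\to0$
uniformly, and moving the root preserves weak convergence, we have
\begin{equation}\label{harm}
\theta_u=\sum_vP(u,v)\theta_v.
\end{equation}

We first show that $\theta_u(\beta(w,M))=0$ for all $w,M$. The number
$a(u)=\sup_M\theta_u(\beta(w,M))$ does not depend on $w$. By
(\ref{harm}) and the maximum principle, both $a(u)$ and
$a_M(u)=\sup_w\theta_u(\beta(w,M))$ are constant on $\tau$. Clearly
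$a_M\to a$. On the event $a>0$, take the least $M$ with $a_M>a/2$ and
put
$$
W=\{w:\theta_u(\beta(w,M))>a/2\text{ for some }u\in\tau\}.
$$
Choose $w_i$ so that $\theta_u(\beta(w_i,M))\to a_M$ for one vertex
$u$. By (\ref{harm}), the same holds for its neighbors, and hence for
all vertices of $\tau$. If $w\in W$, then for some $u$ and all large
$i$ both $\beta(w,M)$ and $\beta(w_i,M)$ have $\theta_u$--measure
greater than $a/2$. Their union has measure at most $a$, so they
intersect. Therefore $f(W)$ has diameter at most $4M$. Its
circumcenter is an equivariant point of the completion of $T$. By
Lemma \ref{nocenter}, $a=0$ almost surely.

Next, for an end $\xi$ of $T$, let $\theta_u(\xi)$ be the decreasing
limit of $\theta_u(\Sh(w,y))$ as $y$ tends to $\xi$ along
$[f(w),\xi)$. This number does not depend on $w$, it satisfies
(\ref{harm}), and $\sum_\xi\theta_u(\xi)\le1$. By the maximum
principle, $\max_\xi\theta_u(\xi)$ is constant on $\tau$. If it is
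positive, it is attained on a finite set of ends of $f(\tau)$, and by
(\ref{harm}) this set does not depend on $u$. Lemma \ref{nocenter}
shows that almost surely all $\theta_u(\xi)$ vanish. By K\"onig's
lemma, the largest $\theta_u$--measure of a shadow $\Sh(u,y)$ of depth
$d$ tends to zero as $d\to\infty$. So we can fix $d$ with
$$
\EE\sum_{y:\,|y-f(u)|=d}\theta_u(\Sh(u,y))^2<\eta.
$$

The vectors $\bigl(Q_t(u,\Sh(u,y))\bigr)_y$ are bounded in the Hilbert
space $L^2(\nu;\ell^2)$. Along our subsequence they converge weakly to
$\bigl(\theta_u(\Sh(u,y))\bigr)_y$, and
$\EE Q_t(u,\beta(u,300d))\to0$. By Mazur's lemma, some convex
combination of the $Q_t$ with large indices satisfies (\ref{Q}).
\end{proof}

\begin{thm}\label{tripods}
Let $\Omega_i$ be finite graphs immersed in $\Gamma$ such that
$\nu_{\Omega_i}$ converges to a measure satisfying $(*)$. Then there
are $d,t\ge1$ with the following property. For every large $i$, the
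universal cover $\tau_i\subseteq\tG$ of some component of $\Omega_i$
contains a non--empty set of vertices $W_i$ such that for each
$u\in W_i$ there are $v_1,v_2,v_3\in W_i\cap N_t(u)$ with
\begin{equation}\label{tri}
|f(v_s)-f(u)|>300d,\qquad (f(v_s),f(v_{s'}))_{f(u)}<d\quad(s\ne s').
\end{equation}
\end{thm}

\begin{proof}
Apply Lemma \ref{spread} with $\eta=1/100$, and let $P^t$ be the
highest power occurring in $Q$. The integrands in (\ref{Q}) are
locally constant, so (\ref{Q}) holds for $\nu_{\Omega_i}$ when $i$ is
large.

Suppose that no non--empty set of vertices of $\Omega_i$ has preimages
with the required property. Then we can delete the vertices of
$\Omega_i$ one by one according to the following rule: a lift $u$ of
the vertex being deleted has no three vertices in $\tau\cap N_t(u)$
which satisfy (\ref{tri}) and project to vertices not deleted before.
Here $\tau$ is the universal cover of the component in question. Three
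vertices in distinct shadows of depth $d$ have pairwise Gromov
products less than $d$. So the vertices of
$(\tau\cap N_t(u))\setminus\beta(u,300d)$ whose projections were not
deleted before that of $u$ lie in at most two such shadows.

The kernel $Q$ induces a symmetric stochastic matrix on $\Omega_i$.
Hence a step from a uniformly chosen vertex leads, with probability at
least $1/2$, to a vertex not deleted before it. By (\ref{Q}) and the
Cauchy--Schwarz inequality, $1/2\le\eta+2\sqrt\eta$, which is false.
\end{proof}

\section{Almost free tuples and uniform non--amenability}

\begin{proof}[Proof of Theorem \ref{girth}]
Suppose that the theorem fails for some $k$ and $\e$, and fix an
integer $D\ge1/\e$. Then there are admissible $n_i\to\infty$ and
homomorphisms $\phi_i:F_k\to B(m_i,n_i)$, given by tuples which are
not $\e$--free and whose girths tend to infinity. By Lemma
\ref{prune}, for large $i$ the corresponding Cayley graphs contain
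finite $D$--thick subgraphs.

Consider core graphs $\Gamma$ immersed in the rose with $k$ petals, so
that their paths are labelled by elements of $F_k$. Call $\Gamma$
{\it bad} if, for $i$ in some subsequence, there are finite graphs
$\Omega_i$ immersed in $\Gamma$ such that
\begin{enumerate}
\item[(i)] the labels of all closed paths of $\Omega_i$ lie in
$\ker\phi_i$;
\item[(ii)] $\nu_{\Omega_i}$ converges to a measure $\nu$ concentrated
on $D$--thick trees.
\end{enumerate}
The rose is bad, and every bad graph has rank at least $2$.

{\it Step 1. Let $\Gamma$, $\Omega_i$, $\nu$ be as above, and let
$\Gamma'\to\Gamma$ be an immersion of a core graph. If the map
$\tau\to\Gamma$ factors through $\Gamma'$ with positive probability,
then $\Gamma'$ is bad.}

Let $U_{i,R}$ be the set of vertices $(x,\gamma)$ of the fiber product
$\Omega_i\times_\Gamma\Gamma'$ such that the $R$--ball about $x$ in
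the universal cover of $\Omega_i$ lifts to $\Gamma'$ with center at
$\gamma$. Write $|\Omega_i|$ for the number of vertices. For each $R$
the ratio $|U_{i,R}|/|\Omega_i|$ has a limit, and these limits
decrease to some $a>0$. Choose $R_i\to\infty$ so slowly that both
$|U_{i,R_i}|/|\Omega_i|$ and $|U_{i,2R_i}|/|\Omega_i|$ tend to $a$.
Let $\Omega_i'$ be the subgraph spanned by $U_{i,R_i}$.

The graph $\Omega'_i$ immerses in $\Gamma'$ and in $\Omega_i$, so it
satisfies (i). At the vertices of $U_{i,2R_i}$, whose proportion tends
to $1$, the universal covers of $\Omega_i'$ and $\Omega_i$ have the
same $R_i$--balls. The map $\Omega'_i\to\Omega_i$ has bounded fibers,
and $a>0$. Hence the proportion of vertices of $\Omega_i'$ at which
$D$--thickness fails tends to zero. This gives (ii) along a
subsequence.

{\it Step 2. There is a bad graph for which $\nu$ satisfies $(*)$.}

Let $r$ be the least rank of a bad graph, and let $\Gamma$ be bad of
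rank $r$. If the image of $\tau$ misses an edge of $\Gamma$, then it
lies in a proper core subgraph, and such a subgraph has smaller rank.
By Step 1, $\tau$ almost surely maps onto $\Gamma$. As $\tau$ is
$D$--thick, each arc of $\Gamma$ whose interior vertices have degree
$2$ has length at most $D+1$. So $\Gamma$ has at most $(3r-3)(D+1)$
edges.

Choose $\Gamma$ with the largest number of edges among the bad graphs
of rank $r$, and let $H\le F_k$ be its fundamental group. Suppose that
$(*)$ fails. There are only countably many finitely generated
subgroups, so $\tau\to\Gamma$ factors with positive probability
through the core graph $\Gamma'$ of a fixed proper subgroup of $H$ of
rank at most $r$. Then $\Gamma'$ is bad, has rank $r$, and maps onto
$\Gamma$. By maximality this map is bijective on edges. The Euler
characteristics agree, so it is also bijective on vertices. Thus the
subgroup is not proper, a contradiction.

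{\it Step 3. The limit action.}

Fix this $\Gamma$ and the corresponding subsequence. By Lemma
\ref{finite}, non--commuting elements $g,h\in H$ generate a subgroup
with infinite image under $\phi_i$ for all large $i$. Indeed, a fixed
non--trivial element of the second derived subgroup of
$\langle g,h\rangle$ eventually survives. After passing to a further
subsequence and renumbering, we can apply Theorem \ref{scale} with
$C=i$ to the image of a fixed basis of $H$. We obtain a lift
$\psi_i:H\to G_{j(i)}$ of $\phi_i|_H$, where the approximating
sequence depends on $i$. The image of the basis has energy $E_i>i$.

Divide the metric of $\X_{j(i)}$ by $E_i$, choose a base point moved
by at most $2$ by the basis, and take an ultralimit. The result is an
$\mathbb R$--tree on which $H$ acts without a global fixed point.
Suppose that $g,h\in H$ fix a non--degenerate arc. Then $\psi_i(g)$
and $\psi_i(h)$ move by $o(E_i)$ two points whose distance is
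comparable to $E_i$. By Theorem \ref{approx}(b), they generate a
virtually cyclic group for almost all $i$, in the sense of the
ultrafilter. Its image in $B(m_i,n_i)$ is finite, so $g$ and $h$
commute. Thus arc stabilizers are cyclic. Let $T$ be the minimal
invariant subtree.

{\it Step 4. The contradiction.}

Take a point $y\in T$, represented by points $y_i\in\X_{j(i)}$. With
$v=g_v\bar v$ as in Lemma \ref{poly}, put $f(v)=g_vy$ and
$f_i(v)=\psi_i(g_v)y_i$. Let $d,t,\tau_i,W_i$ be given by Theorem
\ref{tripods}. There are finitely many $H$--orbits of pairs of
vertices at distance at most $2t$, and for each of them
$$
|f_i(v)-f_i(v')|/E_i\longrightarrow|f(v)-f(v')|
$$
along the ultrafilter. So (\ref{tri}) shows that $f_i(W_i)$ is
$(2dE_i,\,iE_i)$--branching for almost all $i$. Fix such an $i$. By
Theorem \ref{scale}, this set has infinite image in every $\X_l$ with
$l\ge j(i)$.

On the other hand, the fundamental group $\Pi\le H$ of the relevant
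component of $\Omega_i$ acts on $\tau_i$ with finitely many orbits of
vertices. It is finitely generated and lies in $\ker\phi_i$. Hence
$\psi_i(\Pi)$ has trivial image in some $G_l$, and the image of
$f_i(W_i)$ in $\X_l$ is finite. This contradiction proves the theorem.
\end{proof}

To apply Theorem \ref{girth} to generating sets, we need tuples of
large girth. The Magnus embedding provides them.

\begin{lem}\label{magnus}
Let $q$ be a power of a prime $p$. If an $m$--tuple $Y$ in $B(m,q)$
projects to a basis of $(\mathbb Z/p\mathbb Z)^m$, then its girth is
at least $q$.
\end{lem}

\begin{proof}
Let $\mathcal R$ be the free associative algebra over $\mathbb F_p$ on
$t_1,\ldots,t_m$, modulo the monomials of degree $q$. Let $I$ be the
ideal generated by the $t_i$. The group $1+I$ satisfies the law
$x^q=1$, so sending the standard generators $a_i$ to $1+t_i$ defines a
homomorphism $B(m,q)\to1+I$. It maps $y_i$ to $1+t_i'$, where the
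$t_i'$ span $I/I^2$. Therefore $t_i\mapsto t_i'$ is a surjective
endomorphism, and hence an automorphism, of the finite algebra
$\mathcal R$. Thus $w(Y)=1$ implies $w(1+t_1,\ldots,1+t_m)=1$.

Write a non--empty reduced word as
$w=a_{i_1}^{k_1}\cdots a_{i_s}^{k_s}$, with adjacent indices distinct,
and let $k_j=c_jp^{e_j}$ with $p\nmid c_j$. In the expansion of
$w(1+t_1,\ldots,1+t_m)$, the monomial
$t_{i_1}^{p^{e_1}}\cdots t_{i_s}^{p^{e_s}}$ has coefficient
$c_1\cdots c_s\ne0$. Its degree is at most $|w|$, so $w(Y)\ne1$ if
$|w|<q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forest}]
Let $q=p^e$ be the largest prime power dividing $n$. It tends to
infinity with $n$, and it is admissible once $q\ge128$. Any generating
set of $B(m,n)$ contains an $m$--tuple $Y$ projecting to a basis of
$(\mathbb Z/p\mathbb Z)^m$. By Lemma \ref{magnus} and Theorem
\ref{girth}, the image $\bar Y$ of $Y$ in $B(m,q)$ is $\e$--free when
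$n$ is large.

The girth of $Y$ is at least that of $\bar Y$. For a finite set
$A\subseteq B(m,n)$, let $A_s$ be the set of elements of $B(m,q)$ with
at least $s$ preimages in $A$. The number of edges of $A$ lying over a
given edge is at most the number of preimages of either endpoint.
Hence
$$
e_Y(A)\le\sum_{s\ge1}e_{\bar Y}(A_s)\le(1+\e)\sum_{s\ge1}|A_s|
=(1+\e)|A|,
$$
as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
Let $Y\subseteq X$ be an $\e$--free $m$--tuple. For a finite set $A$,
put $A^+=A\cup AY^{\pm1}$. The number of $Y$--edges meeting $A$ is
$2m|A|-e_Y(A)$, and it is at most $e_Y(A^+)$. Hence
$$
|A^+|\ge\frac{2m-1-\e}{1+\e}\,|A|.
$$
Applying this to balls, and to sets of the form
$A\setminus\partial_XA$, gives the two lower bounds. The upper bounds
hold in every $m$--generated group (see \cite{ABL}).
\end{proof}

Corollary \ref{strong} is immediate from Theorem \ref{forest} and the
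next lemma.

\begin{lem}\label{norm}
For every $z\in\mathbb C[F_k]$ and $\eta>0$ there is $\e>0$ such that
$\bigl|\,\|z(Y)\|-\|z\|\,\bigr|\le\eta$ for every $\e$--free
$k$--tuple $Y$ in any group $G$.
\end{lem}

\begin{proof}
We work with the right regular representation, which is equivalent to
the left one. The norm of $z$ is almost attained on a finitely
supported vector, and this vector can be transplanted to $G$ if the
girth is large. So only the upper bound needs proof.

Let $l$ bound the lengths of the words in the support of $z$, and fix
an integer $R$ with $2l\|z\|_1/R\le\eta$. Take finitely supported unit
vectors $\xi,\xi'\in L^2(G)$. Let $\Omega$ be the subgraph of the
Cayley graph spanned by the $l$--neighborhood of their supports. If
$\e$ is small in terms of $R$, each subgraph of $\Omega$ with $a\ge1$
vertices has at most $(1+1/R)(a-1)$ edges. Indeed, it is a forest when
$a<1/\e$, and otherwise $(1+\e)a\le(1+1/R)(a-1)$. Apply the arboricity
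theorem of Nash-Williams \cite{NW} to $\Omega$ with every edge
repeated $R$ times. We obtain $R+1$ forests on the vertex set of
$\Omega$ such that each edge belongs to $R$ of them.

Choose one of these forests at random and root its components. Then
delete the edges whose distance from the root lies in a random residue
class modulo $R$. This partitions the vertices of $\Omega$ into trees
$\sigma$ of diameter at most $2R$, and each edge is lost with
probability at most $2/R$. The ends of a path of length at most $l$
are thus separated with probability at most $2l/R$. By the
Cauchy--Schwarz inequality,
$$
\Bigl|\langle z(Y)\xi,\xi'\rangle-
\EE\sum_\sigma\langle z(Y)(\xi|_\sigma),\xi'|_\sigma\rangle\Bigr|
\le\frac{2l}{R}\|z\|_1\le\eta.
$$
If $1/\e>2R+l$, each $\sigma$ lifts to $F_k$ in such a way that the
compressions of $z(Y)$ and $z$ to it coincide. So the sum has absolute
value at most
$\|z\|\sum_\sigma\|\xi|_\sigma\|\,\|\xi'|_\sigma\|\le\|z\|$.
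\end{proof}

Put $z_k=\sum_{i=1}^k(a_i+a_i^{-1})\in\mathbb C[F_k]$, where $k\ge2$.
Kesten \cite{K} proved that $\|z_k\|=2\sqrt{2k-1}$, and that
$\|z_k(Y)\|>2\sqrt{2k-1}$ unless $Y$ freely generates a free group.
For any $k$--tuple $Y$ in $G$ and any unit vector $v\in L^2(G)$,
\begin{equation}\label{kaz}
\max_i\|y_iv-v\|^2\ge\frac1k\sum_i\|y_iv-v\|^2
\ge2-\frac{\|z_k(Y)\|}{k}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{sub}]
Suppose that there are admissible $n_i\to\infty$ and finite sets
$X_i\subseteq B(m_i,n_i)$ generating infinite subgroups $H_i$, with
$\alpha(H_i,X_i)\to0$. After passing to a subsequence, apply Theorem
\ref{scale} with $C=i$ to get lifts $S_i$ of $X_i$. Form the
ultralimit as in Step 3 above. It is a complete $\mathbb R$--tree. Let
$S$ be the set of its isometries defined by sequences $(s_i)$ with
$s_i\in S_i$. These isometries move the base point by at most $2$ and
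have no common fixed point.

Some element $g=(g_i)$ of $S\cup S^2$ is hyperbolic. Otherwise, by
Serre's lemma, the fixed trees of the elements of $S$ meet pairwise,
and each of them meets the closed unit ball about the base point.
Their intersections with this ball are then bounded closed subtrees
with the finite intersection property. In a complete
$\mathbb R$--tree such a family has a common point.

For almost all $i$, the element $g_i$ is loxodromic, and some
$s_i\in S_i$ lies outside the maximal virtually cyclic subgroup
containing it. Then $g_i$ and $h_i=s_ig_is_i^{-1}$ generate a subgroup
which is not virtually cyclic. By Theorem \ref{approx}(b), the axes of
$g$ and $h=(h_i)$ have bounded intersection. So $g^t$ and $h^t$ freely
generate a free group for some $t\ge 1$. By part 2) of Theorem
\ref{scale}, the girth of the image of $(g_i^t,h_i^t)$ in $H_i$ tends
to infinity along the ultrafilter.

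Now apply Theorem \ref{girth}, Lemma \ref{norm} and (\ref{kaz}),
noting that $2-\sqrt3>1/4$. For almost all $i$, each unit vector of
$L^2(H_i)$ is moved by at least $1/2$ by one of these two elements.
Both have length at most $2t+2$ with respect to $X_i$. Hence
$\alpha(H_i,X_i)\ge1/(4t+4)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a fixed $m$, the lower bound follows from Theorem \ref{forest},
Lemma \ref{norm} and (\ref{kaz}). To make $N$ independent of $m$, we
use the fact that $\alpha(G)\ge\alpha(\bar G)$ for every quotient
$\bar G$ of $G$. Indeed, taking the $L^2$--norms of a unit vector over
the fibers of $G\to\bar G$ gives a unit vector whose displacements are
no larger. Choose $m_0$ with $\alpha(F_{m_0})>\sqrt2-\e/2$, and take
$N$ which works for $\e/2$ and all $m\le m_0$. For $m>m_0$ and
$n\ge N$ we then have
$$
\alpha(B(m,n))\ge\alpha(B(m_0,n))>\sqrt2-\e>\alpha(F_m)-\e.
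$$

For the upper bound, let $A=(a_1,\ldots,a_m)$ be the standard basis of
$B(m,n)$. By Kesten's theorem there is a unit vector $v\ge0$ with
$\langle z_m(A)v,v\rangle>2\sqrt{2m-1}$. Let $w$ be the square root of
the average of $v^2$ over the automorphisms permuting $A$. Then
$\|w\|=1$, and the Cauchy--Schwarz inequality gives
$\langle a_iw,w\rangle\ge\langle z_m(A)v,v\rangle/(2m)$ for each $i$.
Thus $\|a_iw-w\|<\alpha(F_m)$ for all $i$.
\end{proof}

\end{document}
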